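\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\cs}{\mathbin{\#}}
\def\im{\mathop{\rm Im}\nolimits}
\def\re{\mathop{\rm Re}\nolimits}

\begin{document}
\title{Connected summands of symplectic and generalized Calabi-Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent A closed manifold of dimension $2n\ge 6$ is shown to be a connected summand of a closed generalized Calabi-Yau manifold, and indeed of a closed symplectic manifold, precisely when the complement of a point is almost complex. The other summand can be taken to be simply connected. In six dimensions we prove that the connected sum of any closed almost complex manifold with a projective hypersurface of sufficiently high degree is symplectic.
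\end{abstract}

\section{Introduction}

This paper concerns the topology of the closed manifolds which carry the structures introduced by Hitchin in \cite{H}. A {\it generalized Calabi-Yau structure} is a closed complex form $\varphi$ which is a pure spinor for $T\oplus T^*$ and pairs non-trivially with $\bar\varphi$ at every point. A symplectic form gives one, namely $\varphi=\exp i\omega$. Every such structure determines a {\it generalized complex structure}, and every generalized complex manifold is almost complex \cite{MG}. The basic existence problem asks how far these implications can be reversed. We shall solve it in all dimensions $2n\ge 6$, up to connected sum with a simply connected manifold.

In four dimensions connected sums obstruct symplectic forms, by the work of Taubes \cite{T}, and they supplied the first four-manifolds which are generalized complex but neither complex nor symplectic \cite{CG}. In higher dimensions the existence problem for closed symplectic manifolds is open (see \cite{Gh} for a recent account), and the general constructions control only part of the topology. Gompf \cite{Go} realized every finitely presented group as a fundamental group. Fine and Panov \cite{FP} showed that every closed oriented even-dimensional manifold receives a map of some positive degree from a symplectic one. Eliashberg and Murphy \cite{EM} can prescribe the diffeomorphism type, but their forms have a concave boundary or a singular point, and since this is overtwisted it cannot be filled in.

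Our result is that if $M$ is closed, of dimension $2n\ge 6$, and almost complex away from a point, then {\it $M\cs Z$ is symplectic for some closed simply connected manifold $Z$} (Theorem \ref{equiv}). The hypothesis is necessary even for $M\cs Z$ to be generalized complex. When $M$ is stably almost complex, $Z$ is a smooth hypersurface $Q_d\subset\CP^{n+1}$ of any large degree $d$, with an explicit number of copies of $S^n\times S^n$ added or removed (Theorem \ref{main}). In six dimensions no correction is needed, and $M\cs Q_d$ is itself symplectic (Theorem \ref{six}). We do not produce a structure on $M$ alone. For generalized Calabi-Yau structures some summand is unavoidable in general, as the cohomology of $S^6$ shows, but we do not claim that ours is the smallest.

The idea is to use the theorem of Eliashberg and Murphy two dimensions higher. It makes $(M\times D^2)\cs\CP^{n+1}$ symplectic, with concave boundary $M\times S^1$. We then find a Donaldson hypersurface which stays away from the boundary, so that nothing has to be filled in. The homotopy class of its defining section on the boundary can be chosen freely, and if we make it wind once around $S^1$ the hypersurface is bordant to the union of $M$ and a projective hypersurface. The Lefschetz property turns the bordism into a diffeomorphism, after adding copies of $S^n\times S^n$. Finally we supply those copies symplectically, by raising the degree.

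Several of the ideas have precedents. Fine and Panov also cut down a symplectic manifold of higher dimension by Donaldson's theorem \cite{D}. Adding a concentrated section to keep a hypersurface away from a given set is due to Auroux, Gayet and Mohsen \cite{AGM}. Transversality along a contact hypersurface was developed in \cite{IMP}, \cite{P} and \cite{Mo}, and the piece which closes off our hypersurface is in essence a page of a Giroux--Mohsen open book \cite{Gi}. The stable uniqueness of hypersurfaces with the Lefschetz property goes back to Freedman \cite{Fr}, and we use it in the form given by Kreck \cite{K}.

\section{The ambient manifold}

Throughout, $n\ge 3$ and $N=n+1$. Until Theorem \ref{equiv}, $M$ is a closed connected $2n$-manifold with a complex structure on its stable tangent bundle, and the corresponding orientation. A map is {\it $n$-connected} if it is an isomorphism on $\pi_i$ for $i<n$ and is surjective on $\pi_n$.

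\subsection{Concave boundaries}

\begin{definition}\label{pol}
A \emph{concave polarization} of a compact connected symplectic manifold $(B,\omega)$ consists of
\begin{itemize}
\item a collar $Y\times[-1,1]$ of $\partial B=Y\times\{-1\}$ on which $\omega=d(e^t\alpha)$, where $\alpha$ is a contact form on $Y$
\item a Hermitian line bundle $L$ with a unitary connection of curvature $-i\omega$
\item a unitary trivialization of $L$ over the collar in which $\nabla=d-ie^t\alpha$.
\end{itemize}
\end{definition}

\noindent{\bf Example:} Take $\CP^N$ with $L={\mathcal O}(1)$ and the Fubini--Study form, and let $H$ be the hyperplane $z_0=0$. On $\C^N=\CP^N\setminus H$, in the trivialization $z_0/|z_0|$, the connection is $d-i\lambda_0$ with
$$\lambda_0=\frac{\sum(x_jdy_j-y_jdx_j)}{1+|z|^2}.$$
The Liouville vector field of $\lambda_0$ points radially outwards. Thus the complement of a small round ball about the origin has a concave polarization.

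\subsection{The construction}

We use two $h$-principles.
\begin{itemize}
\item Every almost contact structure on a closed manifold is homotopic to an overtwisted contact structure (Borman, Eliashberg and Murphy \cite{BEM}).
\item Let $W_0$ be a compact connected almost complex cobordism of dimension at least six, from $(Y_-,\xi_-)$ to $(Y_+,\xi_+)$. Suppose that both ends are non-empty contact manifolds whose almost contact structures are the induced ones, and that $\xi_-$ is overtwisted. Then the homotopy class of the almost complex structure contains an exact symplectic form $d\lambda$ such that $\lambda$ restricts to contact forms for $\xi_\pm$, and its Liouville field points in along $Y_-$ and out along $Y_+$ (Eliashberg and Murphy \cite[Theorem 1.1]{EM}).
\end{itemize}

Form the boundary connected sum
$$B=(M\times D^2)\,\natural\,(\CP^N\setminus\mbox{ball}),$$
where the ball is as in the example. This is diffeomorphic to $(M\times D^2)\cs\CP^N$. Its boundary is $Y=M\times S^1$, and it contains $M=M\times\{0\}$ and $H$.

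\begin{prp}\label{ambient}
The manifold $B$ has a symplectic form and a concave polarization which agree with those of $\CP^N$ on a closed tubular neighbourhood $\nu$ of $H$. The trivialization of $L$ extends over $B\setminus H$, where $\omega$ is therefore exact, and is $z_0/|z_0|$ on $\nu\setminus H$. The Chern classes of $B$ restrict on the two summands to those of $M$ and $\CP^N$.
\end{prp}
\noindent{\bf Proof:} The map $SO(2N)/U(N)\to SO/U$ is $(2n+1)$-connected, so the stable complex structure of $M$ comes from an almost complex structure on $M\times D^2$. Together with the standard structure on the second summand this extends over $B$.

Let $\nu$ be the complement in $\CP^N$ of a large open round ball, and let $W_0$ be the closure of $B\setminus\nu$. This is an almost complex cobordism from $Y$ to the standard contact sphere $\partial\nu$. After a homotopy near $Y$ the induced structure on $Y$ is an overtwisted contact structure, and we obtain a form $\lambda$ on $W_0$ as above.

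On $\partial\nu$ the form $\lambda$ is $\lambda_0$ times a positive function. Multiplying $\lambda$ by a small constant, we can make this function less than $1$. We then join $W_0$ to $\nu$ by inserting the region of the symplectization between the two contact forms, and lengthen the negative end to make room for a collar. Neither operation changes the diffeomorphism type. The trivial bundle with connection $d-i\lambda$ glues to ${\mathcal O}(1)$ over $\nu$ to give $L$.

\section{Approximately holomorphic sections}

Fix a compatible almost complex structure $J$ on $B$ which is standard on $\nu$. On the collar we take $J$ to be independent of $t$, to preserve $\xi=\ker\alpha$, and to send $\partial/\partial t$ to the Reeb field. Then $dt+i\alpha$ has type $(1,0)$. Put $B_0=B\setminus(Y\times[-1,0))$.

Let $g$ be the metric defined by $\omega$ and $J$. For sections of $L^k$ we write $\nabla=\partial+\bar\partial$, and we measure {\it all norms and distances in the metric $kg$}. The integer $k$ is always large, and $C,c$ denote positive constants independent of $k$.

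\subsection{Peak sections}

For each $p\in B_0$ there are sections $\sigma_{p,0},\dots,\sigma_{p,N}$ of $L^k$ with the following two properties, in which $\rho$ is the distance from $p$ and the constants do not depend on $p$. First,
\begin{equation}
|\nabla^j\sigma_{p,i}|\le Ce^{-c\rho^2}\quad(j\le 2),\qquad
|\nabla^j\bar\partial\sigma_{p,i}|\le Ck^{-1/2}e^{-c\rho^2}\quad(j\le 1).
\label{peak}
\end{equation}
Secondly, write $a\cdot\sigma_p=\sum a_i\sigma_{p,i}$ for $a\in\C^{N+1}$. There is a fixed $\rho_0>0$ such that, when $\rho(x)\le\rho_0$, the linear map
\begin{equation}
a\mapsto\bigl(a\cdot\sigma_p,\ \partial(a\cdot\sigma_p)\bigr)(x)
\label{jet}
\end{equation}
is invertible, with inverse of norm at most $C$.

These are the standard sections of \cite[\S2]{D} and \cite{A}. One takes Darboux coordinates $w_1,\dots,w_N$ for $k\omega$, centred at $p$ and complex linear there, and the corresponding radial gauge. The sections are $e^{-|w|^2/4}$ and $w_ie^{-|w|^2/4}$, cut off at $|w|\sim k^{1/6}$. Their supports have $g$-diameter tending to zero.

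Near $H$ we make a different choice. Fix a smaller closed neighbourhood $\nu_1$ of $H$ in the interior of $\nu$. For $p\in\nu_1$ take unitary homogeneous coordinates $x_0,\dots,x_N$ with $p=[1,0,\dots,0]$, and use the holomorphic sections $x_0^k$ and $\sqrt k\,x_0^{k-1}x_i$. We multiply them by a fixed cut-off function which is $1$ near $\nu_1$ and is supported in the interior of $\nu$. At angular distance $\theta$ from $p$ we have $|x_0|=\cos\theta\le e^{-\theta^2/2}$, so these sections have the same two properties, the errors from the cut-off being exponentially small in $k$. With this choice all the $\sigma_{p,i}$ are holomorphic on a fixed neighbourhood of $H$.

\subsection{Transversality}

We need a section which is uniformly transverse in three senses at once. Results of this kind are in \cite{D}, \cite{IMP}, \cite{P} and \cite{Mo}. We include a direct proof of the exact form required, without any claim of novelty.

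\begin{prp}\label{trans}
There is a constant $\eta\in(0,1)$ such that for all large $k$ there is a section $s$ of $L^k$, holomorphic near $H$ and zero near $\partial B$, with
\begin{equation}
|s|+|\nabla s|+|\nabla^2s|\le C,\qquad |\bar\partial s|+|\nabla\bar\partial s|\le Ck^{-1/2},
\label{sbounds}
\end{equation}
and with
\begin{equation}
|s|+\bigl|\partial s|_E\bigr|\ge\eta\quad\mbox{on } S
\label{strans}
\end{equation}
for each of the three pairs $(S,E)=(B_0,TB)$, $(Y\times\{0\},\xi)$ and $(H,TH)$.
\end{prp}
\noindent{\bf Proof:} In each case $E$ is a complex subbundle of $TB|_S$, of rank $e$ say, and $\dim_\R S\le 2e+1$. Write $j_E(s)$ for the left hand side of (\ref{strans}).

Choose a maximal set $P\subset B_0$ of points at mutual distance at least $\rho_0$. The balls $D_q$ of radius $\rho_0$ about the points $q\in P$ cover $B_0$. By comparison of volumes, a ball of radius $\rho$ contains at most $C(1+\rho)^{2N}$ points of $P$. Let the vectors $a_p$, for $p\in P$, be independent and uniformly distributed in the unit ball of $\C^{N+1}$, and put
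$$s=\sum_{p\in P}a_p\cdot\sigma_p.$$
By (\ref{peak}), this sum and all its partial sums satisfy (\ref{sbounds}).

Let $s_q$ be the partial sum over the points within distance $\rho_1$ of $q$. By (\ref{peak}) again, we can take $\rho_1=C\sqrt{\log(1/\eta)}$ and have $j_E(s-s_q)\le\eta$ on $S\cap D_q$. Here and in the rest of this proof $C$ is also independent of the small number $\eta$. Let $A_q$ be the event that, for one of the three pairs, $j_E(s_q)<2\eta$ somewhere on $S\cap D_q$. It is enough to avoid all the $A_q$.

Cover $S\cap D_q$ by at most $C\eta^{-\dim S}$ balls of radius $\eta$ with centres in $S\cap D_q$. The function $j_E(s_q)$ is uniformly Lipschitz by (\ref{sbounds}), so if it is less than $2\eta$ somewhere then it is at most $C\eta$ at one of the centres. Fix a centre, and fix $a_p$ for all $p\ne q$. By (\ref{jet}) this inequality confines $e+1$ complex linear coordinates of $a_q$ to discs of radius $C\eta$, so it has probability at most $C\eta^{2e+2}$. Since $\dim S\le 2e+1$, the probability of $A_q$ is at most $C\eta$.

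The Lov\'asz local lemma \cite[Chapter 5]{AS} says that finitely many events can be avoided simultaneously if each has probability at most $\epsilon$, each is independent of the collection of all but $\Delta$ of the others, and $3\epsilon(\Delta+1)\le 1$. Now $A_q$ is independent of the collection of those $A_{q'}$ with $q'$ at distance more than $2\rho_1$ from $q$. Hence $\Delta+1\le C(\log(1/\eta))^N$, and the condition holds for a small $\eta$ which does not depend on $k$.

\subsection{A section concentrated at the boundary}

Let $\zeta:Y=M\times S^1\to S^1\subset\C$ be the projection. In the trivialization over the collar define
$$u=\zeta\exp\bigl(-k(e^t-1)\bigr).$$
Then
\begin{equation}
\nabla u=\bigl(-ke^t(dt+i\alpha)+\zeta^{-1}d\zeta\bigr)u.
\label{nablau}
\end{equation}
The first term has type $(1,0)$ and vanishes on $\xi$. A fixed $1$-form has norm of order $k^{-1/2}$, so if we put $m=\sqrt k\,|u|$ we obtain
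\begin{equation}
cm\le|\partial u|\le Cm,\qquad |\bar\partial u|+\bigl|\partial u|_\xi\bigr|\le Cm/k,\qquad |\nabla\bar\partial u|\le Cm/\sqrt k.
\label{ubounds}
\end{equation}
Cut $u$ off between $t=1/4$ and $t=1/2$, and extend it by zero. This changes $u$ and its first two derivatives by $O(e^{-ck})$, which will affect none of the estimates below.

The section we want is
$$\psi=s-u.$$
From (\ref{sbounds}) and (\ref{ubounds}),
\begin{equation}
|\bar\partial\psi|\le C(k^{-1/2}+m/k),\qquad |\nabla\bar\partial\psi|\le Ck^{-1/2}(1+m).
\label{psibounds}
\end{equation}
Since $|\partial s|\le C$, there is also a constant $m_1$ such that
\begin{equation}
|\partial\psi|\ge cm\ge 1\quad\mbox{wherever } m\ge m_1.
\label{large}
\end{equation}

\begin{lem}\label{lower}
For large $k$ we have $|\psi|+|\partial\psi|\ge\eta/2$ on the whole of $B$.
\end{lem}
\noindent{\bf Proof:} Where $m\ge m_1$ this is (\ref{large}). That case includes the region $t\le 0$, on which $m\ge\sqrt k$, so we can now work on $B_0$.

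Choose a constant $m_0>0$ so small that $m\le m_0$ implies $|u|+|\partial u|\le\eta/2$. At such points the result follows from (\ref{strans}) for $(B_0,TB)$.

There remains the region $m_0\le m\le m_1$. Here $\exp(-k(e^t-1))\ge m_0k^{-1/2}$, so $0\le t\le C(\log k)/k$. The distance to $Y\times\{0\}$ is therefore $O(k^{-1/2}\log k)$. By (\ref{sbounds}), and (\ref{strans}) for $(Y\times\{0\},\xi)$, we have $|s|+\bigl|\partial s|_\xi\bigr|\ge 3\eta/4$ for large $k$. But in this region $u$ and $\partial u|_\xi$ are $O(k^{-1/2})$ by (\ref{ubounds}), and the lemma follows.

\section{The hypersurface}

Let $X$ be the zero set of $\psi$.

\begin{prp}\label{hyper}
For large $k$, the section $\psi$ is transverse to zero and $X$ is a closed symplectic submanifold of the interior of $B$. Near $H$ it is a complex submanifold, and it meets $H$ transversally in a smooth algebraic hypersurface $\Sigma\subset H$ of degree $k$. The inclusion $X\to B$ is $n$-connected.
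\end{prp}
\noindent{\bf Proof:} Near $\partial B$ we have $\psi=-u\ne 0$. On $X$ we have $|u|=|s|\le C$, so $m\le C\sqrt k$, and (\ref{psibounds}) and Lemma \ref{lower} give
$$|\bar\partial\psi|\le Ck^{-1/2}<\eta/2\le|\partial\psi|.$$
A real linear map $\C^N\to\C$ whose complex linear part is larger than its antilinear part is surjective and has symplectic kernel \cite[\S1]{D}. This proves the first statement. Near $H$ the section $\psi=s$ is holomorphic, so the second follows from (\ref{strans}) for $(H,TH)$.

For the last statement we follow Donaldson's Morse-theoretic argument, with the function $\tau=\log|\psi|$ on $B\setminus X$. Put $\theta=\nabla\psi/\psi$ and $\beta=\bar\partial\psi/\psi$. Then $d\tau=\re\theta$ and $d\theta=-ik\omega$. Taking the real part of $\theta\circ J=i\theta-2i\beta$ and differentiating, we find
\begin{equation}
d(-d\tau\circ J)=-k\omega-2\,d\im\beta.
\label{levi}
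\end{equation}

At a critical point of $\tau$ we have $\re\theta=0$, and so $|\partial\psi|=|\bar\partial\psi|$. For large $k$, comparison of (\ref{psibounds}) with (\ref{large}) shows that $m<m_1$ there. Hence $|\nabla\psi|$ and $|\nabla\bar\partial\psi|$ are $O(k^{-1/2})$, and Lemma \ref{lower} gives $|\psi|\ge\eta/4$. Thus $|d\beta|=O(k^{-1/2})$. Evaluating (\ref{levi}) on $(v,Jv)$, we see that the Hessian satisfies
$$D^2\tau(v,v)+D^2\tau(Jv,Jv)<0\qquad(v\ne 0).$$
This property of the critical points persists when $\tau$ is made Morse by a $C^2$-small perturbation near its compact critical set. Any real subspace of $\C^N$ of dimension greater than $N$ contains a complex line, so every critical point has index at least $N$.

Near $\partial B$ we have $\tau=-k(e^t-1)$, which is constant on the boundary and increases towards it. For large $k$ this boundary value is the maximum of $\tau$. A very negative sublevel set, together with $X$, is a tubular neighbourhood of $X$. So $B$ is obtained from that neighbourhood by attaching handles of index at least $N=n+1$, as required.
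\vskip .25cm
From now on $k$ is fixed.

\section{The diffeomorphism type}

\subsection{Stable classification}

Let $f(z_1,\dots,z_N)$ be the homogeneous polynomial $\psi|_H$, and let $Q\subset\CP^N$ be the smooth hypersurface $f=Az_0^k$. We take the constant $A$ so large that $Q$ misses the ball which was removed, and we regard $Q$ as lying in $B$. Both $X$ and $Q$ contain $\Sigma$, with normal bundle ${\mathcal O}(1)$.

We shall use Kreck's theorem \cite[Theorem 2]{K} in the following form. Fix a connected finite complex with a stable vector bundle, and call a map from a manifold to this complex {\it normal} if it comes with an isomorphism between the stable normal bundle and the pull-back. Suppose two compact connected $2n$-manifolds with the same boundary have $n$-connected normal maps, which agree on the boundary and are normally bordant relative to it. Then the two manifolds become diffeomorphic, relative to the boundary, after connected sums with copies of $S^n\times S^n$.

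\begin{prp}\label{stable}
For some $r,r'\ge 0$ there is an orientation-preserving diffeomorphism
$$X\cs r(S^n\times S^n)\cong M\cs Q\cs r'(S^n\times S^n)$$
which is the identity on $\Sigma$ and on its normal bundle. The difference $r'-r$ is equal to
\begin{equation}
\ell=\frac{(-1)^n}{2}\bigl(c_n[M]-\chi(M)+2\bigr).
\label{ell}
\end{equation}
\end{prp}
\noindent{\bf Proof:} Define a second section $\psi_0$ of $L^k$ as follows. On $\CP^N\setminus\mbox{ball}$ it is $f-Az_0^k$. On $M\times D^2$, where $L$ is trivialized, it is the coordinate of $D^2$. We join these without introducing zeros. The zero set is the disjoint union $M\sqcup Q$.

On $Y$ both $\psi$ and $\psi_0$ are homotopic to $\zeta$ through nowhere vanishing functions. This is the purpose of the factor $\zeta$ in $u$. We may therefore alter $\psi_0$ in a collar, without changing its zero set, so that it equals $\psi$ near $\partial B$.

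On $H$ the two sections are both equal to $f$, which is transverse to zero. Interpolate between them near $H$, using a cut-off function of the distance to $H$. In a small enough neighbourhood the derivative parallel to $H$ remains surjective along the zero set. Thus, after an isotopy of $X$ which fixes $\Sigma$ and its normal bundle, we may assume that $\psi=\psi_0$ near a small closed tubular neighbourhood $\nu_2$ of $H$, and that $X\cap\nu_2$ is a disc bundle over $\Sigma$.

Let $W$ be the closure of $B\setminus\nu_2$, which is $M\times D^2$ with a ball removed, and put
$$X_0=X\cap W,\qquad V=Q\cap W.$$
Then $V$ is the Milnor fibre of $f$, and $X_0$ and $V$ have the same boundary, the link of $f$. By \cite{Mi}, $V$ is $(n-1)$-connected and the link is $(n-2)$-connected, hence simply connected.

Over $W$ the sections $\psi$ and $\psi_0$ are functions which agree near $\partial W$. The zero set of a generic homotopy between them is a submanifold of $W\times[0,1]$ with framed normal bundle. If we equip $W$ with its own stable normal bundle, this is a normal bordism, relative to the boundary, from $X_0$ to $M\sqcup V$. Adding a $1$-handle, we have a normal bordism from $X_0$ to $M\cs V$. We check that both ends map to $W$ by $n$-connected maps.

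Let $M_0$ be $M$ with a ball removed. The map $M_0\to M\cs V$ is $(n-1)$-connected, and its composite with $M\cs V\to W$ is $(2n-1)$-connected. Hence $M\cs V\to W$ is $n$-connected.

For $X_0$, note that $H$, $\partial\nu_2$, $\Sigma$ and the link are all simply connected. By van Kampen's theorem and Proposition \ref{hyper}, $X_0$, $X$, $B$ and $W$ are connected and have the same fundamental group $\pi$. With coefficients in $\Z\pi$, the exact sequence of the triple $(B,X\cup W,X)$ becomes, by excision and the Thom isomorphism,
$$H_{i-1}(H,\Sigma)\to H_i(W,X_0)\to H_i(B,X).$$
For $i\le n$ the first group vanishes by the classical Lefschetz theorem, and the last by Proposition \ref{hyper}. The relative Hurewicz theorem shows that $X_0\to W$ is $n$-connected.

Kreck's theorem now applies, and we extend the resulting diffeomorphism by the identity over $X\cap\nu_2$.

It remains to find $r'-r$. The symplectic submanifold $X$ has normal bundle $L^k$, and the bordism shows that $[X]=[M]+[Q]$ in $H_{2n}(B)$. Since $L$ is trivial on $M$, Proposition \ref{ambient} gives
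$$\chi(X)=c_n[X]=\bigl\langle c(B)\,c(L^k)^{-1},[M]+[Q]\bigr\rangle=c_n[M]+\chi(Q).$$
On the other hand the diffeomorphism gives
$$\chi(X)=\chi(M)+\chi(Q)-2+2(-1)^n(r'-r),$$
and (\ref{ell}) follows.

\subsection{Raising the degree}

Suppose two closed symplectic manifolds $X_1$ and $X_2$ contain the same closed symplectic manifold $\Sigma$ in codimension two, with dual normal bundles. Remove tubular neighbourhoods of $\Sigma$ and glue the boundaries by the duality. Gompf \cite{Go} showed that the result $X_1\cs_\Sigma X_2$ has a symplectic form which agrees with the given ones away from the neck. We use this to add the $r$ missing summands to $X$. As before, $Q_d$ denotes a smooth hypersurface of degree $d$ in $\CP^{n+1}$.

\begin{lem}\label{cap}
For all sufficiently large $d$ there is a closed K\"ahler manifold $R$ which contains $\Sigma$, with its Fubini--Study form, as a hypersurface with normal bundle ${\mathcal O}(-1)$, and is such that
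\begin{itemize}
\item $Q\cs_\Sigma R\cong Q_d$
\item $R\cong R'\cs r(S^n\times S^n)$ for a smooth manifold $R'\supset\Sigma$, the connected sums being taken away from $\Sigma$.
\end{itemize}
\end{lem}
\noindent{\bf Proof:} Consider the polynomials $F$ on $\C^N$ of degree at most $d$ whose lowest order term at the origin is $f$. For $d>k$ and generic $F$, Bertini's theorem shows that the projective hypersurface $F=0$ has degree $d$ and is singular only at the origin. Let $R$ be its proper transform in the blow-up of $\CP^N$ at the origin. It is smooth, and meets the exceptional divisor in $\Sigma$, with normal bundle ${\mathcal O}(-1)$. The blow-up lies in $\CP^N\times\CP^n$, and the product K\"ahler form has the required restriction to $\Sigma$.

In the total space of the family $F=A\epsilon^k$, for small $\epsilon\in\C$, blow up the point $z=0$, $\epsilon=0$. The result is smooth, and the fibre over $\epsilon=0$ is the reduced union of $Q$ and $R$, crossing normally along $\Sigma$. A nearby fibre, which is a smooth hypersurface of degree $d$, is therefore diffeomorphic to $Q\cs_\Sigma R$.

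For the second property, consider the Milnor fibre of the singularity
$$z_1^3+z_2^{11}+z_3^2+\dots+z_N^2.$$
It is parallelizable and $(n-1)$-connected. Its intersection form is unimodular of rank $20$, and for even $n$ is even with signature $\pm16$ \cite{Br}, \cite{Mi}. In either parity it therefore contains a hyperbolic pair on which the quadratic refinement vanishes. Since $n\ge 3$, such a pair is represented by embedded spheres with trivial normal bundles which meet transversally in one point \cite{KM}. So the Milnor fibre contains a copy of $S^n\times S^n$ with a ball removed.

When $d$ is large we can prescribe the jets of $F$, to any fixed order, at $r$ further points. We can thus find one such polynomial which has this singularity at each of those points. For a generic $F$ close to it, $R\setminus\Sigma$ contains $r$ disjoint copies of the Milnor fibre, which proves the lemma.

\subsection{The existence theorem}

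\begin{thm}\label{main}
Let $M$ be a closed connected stably almost complex manifold of dimension $2n\ge 6$, and define $\ell$ by (\ref{ell}). For every sufficiently large $d$ there is a closed simply connected manifold $Z$, with
$$Z\cong Q_d\cs\ell(S^n\times S^n)\ \mbox{ if }\ell\ge 0,\qquad Z\cs|\ell|(S^n\times S^n)\cong Q_d\ \mbox{ if }\ell<0,$$
such that $M\cs Z$ has a symplectic form. The form is exact on the summand $M\setminus\mbox{\rm ball}$.
\end{thm}
\noindent{\bf Proof:} The manifold $X\cs_\Sigma R$ is symplectic. By Lemma \ref{cap} and Proposition \ref{stable},
$$X\cs_\Sigma R\cong\bigl(X\cs r(S^n\times S^n)\bigr)\cs_\Sigma R'\cong M\cs(Q\cs_\Sigma R')\cs r'(S^n\times S^n).$$
Put $Z=(Q\cs_\Sigma R')\cs r'(S^n\times S^n)$. We have $Q_d\cong(Q\cs_\Sigma R')\cs r(S^n\times S^n)$ and $r'-r=\ell$, so $Z$ is as described. It is simply connected because $Q_d$ is.

The form is exact on $X\setminus\Sigma\subset B\setminus H$. Since $H^2(S^n\times S^n)=0$, its class vanishes on the part $X_0\cs r(S^n\times S^n)$ of $X\cs_\Sigma R$, and this part contains the summand $M\setminus\mbox{ball}$.

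\begin{thm}\label{equiv}
For a closed connected manifold $M$ of dimension $2n\ge 6$, the following are equivalent:

\noindent a) the complement of a point in $M$ is almost complex;

\noindent b) $M\cs Z$ is generalized complex for some closed manifold $Z$;

\noindent c) $M\cs Z$ is generalized Calabi-Yau for some closed manifold $Z$;

\noindent d) $M\cs Z$ is symplectic for some closed simply connected manifold $Z$.
\end{thm}
\noindent{\bf Proof:} The implications d) $\Rightarrow$ c) $\Rightarrow$ b) are in \cite[\S4]{H}. Since a generalized complex manifold is almost complex \cite{MG}, b) implies a).

Assume a), and let $M_0$ be $M$ with a ball removed. Then $M_0\times[0,1]$ is stably almost complex, and so is its boundary $M\cs(-M)$. Kill the fundamental group of the summand $-M$ by surgeries on circles, to obtain a simply connected manifold $M'$. The stable complex structure extends over the traces of these surgeries because $\pi_1(SO/U)=0$. Theorem \ref{main} applied to $M\cs M'$ gives d).
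\vskip .25cm
\noindent{\bf Remarks:}

\noindent 1. The restriction on the dimension is sharp. The four-manifold $M=\CP^2\cs\CP^2$ is almost complex away from a point, but with its usual orientation no $M\cs Z$ is symplectic \cite{T}. Replacing $M$ by $M\cs(-M)$ gives an example for both orientations.

\noindent 2. Collapsing $Z$ gives a map of degree one from a symplectic manifold onto any closed connected stably almost complex $M$ of dimension $2n\ge 6$, and this map is an isomorphism on $\pi_1$. So in these dimensions an integral homology class of a connected space is represented by a closed symplectic manifold if and only if it is represented by a closed stably almost complex one. A positive multiple of any class has the latter property, so this contains the corresponding cases of the theorem of Fine and Panov \cite{FP}.

\section{The six-dimensional case}

A closed oriented six-manifold is almost complex exactly when $w_2$ has an integral lift. In this dimension the result takes its simplest form.

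\begin{thm}\label{six}
Let $M$ be a closed connected almost complex six-manifold, and let $Q_d\subset\CP^4$ be a smooth hypersurface of degree $d$. Then $M\cs Q_d$ is symplectic for all sufficiently large $d$.
\end{thm}
\noindent{\bf Proof:} The almost complex structure has $c_3[M]=\chi(M)$. The sphere $S^6$ has an almost complex structure with $c_3=2$, and its negative in complex bordism is a stable complex structure on $S^6$ with $c_3=-2$. Taking the connected sum with the latter, we obtain a stable complex structure on $M$ with $c_3[M]=\chi(M)-2$. Then $\ell=0$ in Theorem \ref{main}.
\vskip .25cm
\noindent{\bf Examples:}

\noindent 1. For large $d$ the manifold $T^6\cs T^6\cs Q_d$ is symplectic. The two tori may be replaced by any finite collection of closed spin six-manifolds.

\noindent 2. For large $d$ the manifold $(S^1\times S^5)\cs Q_d$ is symplectic. It has $b_1=b_2=1$ and contains a non-separating five-sphere.
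\vskip .25cm
We return finally to the variational problem of \cite{H}. Hitchin showed that the generalized Calabi-Yau structures on a closed six-manifold are the stable critical points of a volume functional on a cohomology class. For a symplectic form with the strong Lefschetz property, he showed that the critical point is non-degenerate transverse to the symmetries, and that a local moduli space is given by an open set in the even cohomology. Theorem \ref{six} provides critical points on $M\cs Q_d$ for every $M$, and a condition on $M$ alone makes them non-degenerate.

\begin{prp}
In Theorem \ref{six}, suppose there is a class $a\in H^2(M,\R)$ such that multiplication by $a^2$ from $H^1$ to $H^5$, and by $a$ from $H^2$ to $H^4$, are isomorphisms. Then for large $d$ a non-empty open set in $H^{ev}(M\cs Q_d,\R)$ is a local moduli space of generalized Calabi-Yau structures.
\end{prp}
\noindent{\bf Proof:} The form $\omega$ of Theorem \ref{main} is exact on the first summand, so its class is a non-zero multiple of the hyperplane class of $Q_d$. For small $\epsilon\ne 0$ the class $[\omega]+\epsilon a$ contains a symplectic form. Classes of positive degree from different summands have product zero, so this form has the strong Lefschetz property, and the results of \cite[\S6]{H} apply.
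\vskip .25cm
Nothing is required of $a^3$ here. In particular the hypothesis holds whenever $b_1(M)=b_2(M)=0$, although such an $M$ is never symplectic itself.

\end{document}
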